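\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Trace}{{\rm Trace}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}

\begin{document}
\title[Character sums on curves]{Monodromy groups of character sums on curves with at least six parameters}
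\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a curve generate a commutative algebraic group of dimension at least six over a finite field, and have trivial stabilizer in it. We twist an arbitrary irreducible local system on the curve by the characters of the group. We show that, in every characteristic, the geometric monodromy group of the resulting family of sums contains $SL$, $Sp$ or $SO$, unless the family is built from quadratic forms on the additive group, as in Kubert's examples. In that case the monodromy group is finite.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: the general setting}
Throughout, $\F$ is a finite field of characteristic $p$, $k$ is an algebraic closure of $\F$, and sheaves are $\overline{\Q_\ell}$-sheaves for some prime $\ell\neq p$. We choose a square root of $p$ in $\overline{\Q_\ell}$. We are given
\begin{itemize}
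\item a connected commutative algebraic group $A/\F$ of dimension $n\ge 2$;
\item a geometrically irreducible closed curve $X\subset A$ which generates $A$, meaning that $X_k$ lies in no coset of a proper closed subgroup of $A_k$;
\item a geometrically irreducible local system $\sF$, pure of weight zero, on a smooth dense open set of $X$.
\end{itemize}
For $E/\F$ a finite extension and $\chi$ a character of $A(E)$, we form the sum
$$S(\chi):=-\sum_{x\in X(E)}\Trace({\rm Frob}_{E,x}|\sF)\chi(x)/\sqrt{\#E},$$
in which $\sF$ stands for its middle extension. When $A=\G_a^n$ and $\psi_E$ is a nontrivial additive character of $E$, these are the families
$$(t_1,\ldots,t_n)\mapsto-\sum_x\Trace({\rm Frob}_{E,x}|\sF)\,\psi_E\Big(\sum_it_if_i(x)\Big)/\sqrt{\#E},$$
with $f_1,\ldots,f_n$ functions on a curve. Other choices of $A$ give twists by multiplicative characters, by Witt vector characters, and by the Hecke characters coming from any quotient of a generalized Jacobian.

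The monodromy group is defined by Forey, Fres\'an and Kowalski \cite[Theorem 1 and Chapter 3]{FFK}, as follows. Let $M$ be the perverse sheaf on $A$ obtained from $\sF(1/2)[1]$ by intermediate extension. For all but $O((\#E)^{n-1})$ characters $\chi$ of $A(E)$, the compactly supported cohomology of $M\otimes\sL_\chi$ on $A_k$ is concentrated in degree zero and has a fixed dimension $D$. The same holds for every perverse sheaf defined over a finite field, and those with $D=0$ are called negligible. Modulo negligible objects, the convolutions $*_!$ and $*_*$ agree, and they make these perverse sheaves on $A_k$ into a neutral Tannakian category. Its unit is the skyscraper sheaf $\delta_0$, and $M^\vee$ is the pullback by $-1$ of the Verdier dual of $M$. The Tannakian group of $M$ is an irreducible reductive subgroup
$$G_{geom}\subset GL(D).$$
It is normal in the arithmetic group which governs the distribution of the $S(\chi)$. When $A$ is unipotent, the Fourier transform \cite{Sai} turns convolution into tensor product. Then $G_{geom}$ is the usual geometric monodromy group of the local system, on a dense open set of the dual group, whose traces are the $S(\chi)$.

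We will assume that $X$ has \emph{trivial stabilizer}: $X+c=X$ with $c\in A(k)$ only for $c=0$. This is a normalization. The stabilizer $H$ is always finite, and the direct image of $M$ on $A/H$ is a sum of objects of the same kind on $X/H$. For $A=\G_a^n$, passing to $A/H$ amounts to pulling the family back by an isogeny of the parameter space.

We say that $(X,\sF)$ is \emph{symmetric} if, for some $c\in A(k)$, the map $\iota(x)=c-x$ preserves $X$ and $\iota^\star\sF\cong\sF^\vee$ geometrically. Then $M^\vee$ is a translate of $M$, so $G_{geom}$ preserves a symplectic or an orthogonal form up to scalars. Accordingly we put $G_{cl}:=Sp(D)$ or $G_{cl}:=O(D)$. If $(X,\sF)$ is not symmetric, we put $G_{cl}:=GL(D)$.

For a rational map $\phi$ from $\A^1_k$ to $A_k$, define a rational map on $\A^4_k$ by
$$\Delta^3\phi(w,h_1,h_2,h_3):=\sum_{\epsilon\in\{0,1\}^3}(-1)^{\epsilon_1+\epsilon_2+\epsilon_3}\phi(w+\epsilon_1h_1+\epsilon_2h_2+\epsilon_3h_3).$$
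For $\sL$ of rank one, define $\Delta^3\sL$ in the same way, using tensor products and duals. A morphism $\phi:\A^1_k\to A_k$ is \emph{quadratic} if $\Delta^3\phi=0$. A rank one local system $\sL$ on $\A^1_k$ is \emph{quadratic} if $\Delta^3\sL$ is trivial.

\begin{defn}\label{gaussian}
The pair $(X,\sF)$ is \emph{Gaussian} if $k(X)=k(z)$ for some function $z$, and there are an integer $N\ge1$ prime to $p$ and a nonzero additive polynomial $L\in k[w]$ such that the substitution $z=L(w)^N$ turns the inclusion $X\subset A$ into a quadratic morphism and turns $\sF$ into a direct sum of quadratic rank one local systems.
\end{defn}

Kubert's exponents $q+1$, $(q+1)/2$ and $(q^a+1)/(q+1)$ with $a$ odd, for $q$ a power of $p$ \cite[Section 4]{Ka-RLSA}, give Gaussian pairs with $N=1$, $2$ and $q+1$; see the Appendix. For a group $G\subset GL(V)$, we write $M_{2r}(G):=\dim {\rm End}_G(V^{\otimes r})$.

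\begin{thm}\label{main}
Suppose that $X$ has trivial stabilizer.
\begin{itemize}
\item[(1)] If $(X,\sF)$ is Gaussian, then $G_{geom}$ is finite.
\item[(2)] If $(X,\sF)$ is not Gaussian and $n\ge6$, then $G_{geom}$ contains the derived group $SL(D)$, $Sp(D)$ or $SO(D)$ of $G_{cl}$.
\item[(3)] If $(X,\sF)$ is not Gaussian and $n\ge4$, then $M_{2r}(G_{geom})=M_{2r}(G_{cl})$ for all $r\le n-2$, and $G_{geom}$ either contains the derived group of $G_{cl}$ or is finite modulo scalars.
\end{itemize}
\end{thm}

No condition is placed on $p$, on the genus or the singularities of $X$, or on the rank or the ramification of $\sF$. Gaussian pairs are easy to rule out (Proposition \ref{finite}), and we obtain the following.

\begin{cor}\label{big}
Suppose that $n\ge6$ and that $X$ has trivial stabilizer. Then $G_{geom}$ contains the derived group of $G_{cl}$ under any one of the following conditions.
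\begin{itemize}
\item[(1)] $A$ is not killed by $p$ (by $4$, if $p=2$); for instance, $A$ is not unipotent.
\item[(2)] The normalization of $X_k$ is not $\A^1$.
\item[(3)] $\sF$ has infinite geometric monodromy.
\end{itemize}
\end{cor}

Katz and Rojas-Le\'on \cite{Ka-RL} showed that the sums attached to $x^7+tx$ in characteristic $5$ have monodromy group $2.J_2$. They asked how many cases of finite monodromy there are besides Kubert's. For families of monomials on the line, with $\sF$ a Kummer sheaf, Katz and Tiep \cite[Theorems 10.2.6 and 11.2.3]{Ka-Ti} gave the complete list, for any number of parameters. Garc\'ia-Cort\'es and Rojas-Le\'on \cite{GC-RL} treated the families $sf(x)+tx$ with $f$ a binomial or of Belyi type. Theorem \ref{main} says that, from six parameters on, Kubert's mechanism is the only source of small monodromy, on any curve and with any coefficients.

The use of moments to prove that a monodromy group is large was developed by Katz \cite{Ka-LA, Ka-MMP}, and rests on Larsen's alternative and on a theorem of Guralnick and Tiep \cite{G-T}. The moments can be computed when the functions $f_i$ separate enough points \cite{Ka-MMP}, for the full family of Witt vector characters \cite{Saw}, and more generally when $X$ is known to be a Sidon set in $A$ \cite{FFK}. For subvarieties of complex abelian varieties there are general results by other methods \cite{JKLM}. Our task is to compute the moments with no such hypothesis.

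In the first part of this paper (Section 2) we prove finiteness in the Gaussian case, by the familiar evaluation of quadratic sums, cf. \cite{vdG-vdV}. In the second part (Sections 3--5) we study the equation $\sum\pm x_i=0$ on $X$, and show that an unexpected family of solutions can contribute to a moment only if $(X,\sF)$ is Gaussian. Three older ideas enter. We differentiate the equation, as Lie and Wirtinger did for translation manifolds. We apply the classification of finite simple groups to a hyperplane section, as in \cite{Ra} and \cite{Kad}; here we use a theorem of Kantor \cite{Kan}. Finally we take differences, as in the Darmois--Skitovich characterization of the normal distribution \cite[Chapter 3]{KLR}. Section 6 completes the proof.

Part (2) of Theorem \ref{main} is false for $n=4$, see Remark \ref{four}. We do not know whether it holds for $n=5$.

\section{Finiteness of the monodromy in the Gaussian case}

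\begin{prop}\label{finite}
Let $(X,\sF)$ be Gaussian. Then $A$ is killed by $p$ (by $4$, if $p=2$), the normalization of $X_k$ is $\A^1$, and both $G_{geom}$ and the geometric monodromy group of $\sF$ are finite.
\end{prop}
\begin{proof}
Let $\phi:\A^1_k\to A_k$ be the quadratic morphism of Definition \ref{gaussian}, and put $\phi_0:=\phi-\phi(0)$. The map $b(v,w):=\phi_0(v+w)-\phi_0(v)-\phi_0(w)$ is biadditive, hence killed by $p$, and
$$0=\phi_0(pw)=p\phi_0(w)+\binom p2b(w,w).$$
The values of $\phi_0$ generate $A$, so the first assertion follows. In particular $A$ is unipotent, $\phi$ is finite, and the $z$-line is the normalization of $X_k$. A rank one local system on $\A^1_k$ has finite order, so $\sF$ has finite geometric monodromy.

Geometrically, $M$ is a direct summand of $\phi_\star\sL(1/2)[1]$ for some quadratic $\sL$. Enlarge $\F$ so that $\phi$ and $\sL$ are defined over it, with $\sL$ of finite order and of trace $1$ at the origin. On a dense open set of the dual of $A$, the Fourier transform gives a local system $\sG$, pure of weight zero, with traces
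$$T(\chi)=-\sum_{w\in E}\theta(w)/\sqrt{\#E},\qquad\theta(w):=\Trace({\rm Frob}_{E,w}|\sL)\chi(\phi(w)).$$
The multiplicative third differences of $\theta$ are trivial, so
$$(v,w)\mapsto\frac{\theta(v+w)\theta(0)}{\theta(v)\theta(w)}$$
is a bicharacter of $E$. On its radical $R$, the function $\theta/\theta(0)$ is a character, and
$$|T(\chi)|^2=\sum_{v\in R}\theta(v)/\theta(0)\in\{0,\#R\}.$$
Thus the Frobenius traces of $\sG\otimes\sG^\vee$ are bounded integers. By Chebotarev, the character of $\sG\otimes\sG^\vee$ takes finitely many values on the arithmetic monodromy group of $\sG$. The identity component of that group therefore acts trivially on $\sG\otimes\sG^\vee$, so by scalars on $\sG$. The identity component of the geometric monodromy group of $\sG$ is semisimple \cite[1.3.9 and 3.4.1]{De}, hence trivial. This geometric monodromy group has $G_{geom}$ as a quotient.
\end{proof}

\section{Relations among generic points}
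In Sections 3--5 we work over $k$, and $X$ has trivial stabilizer. Fix an algebraically closed extension $\Omega/k$ of infinite transcendence degree. An $\Omega$-point of a curve is \emph{generic} if it is not a $k$-point. \emph{Independent}, without qualification, means algebraically independent over $k$. For $K\subset\Omega$ we write $\overline K$ for its algebraic closure, and $\Gal_K:=\Aut(\overline K/K)$. If $K_1$ and $K_2$ are independent, then $\overline{K_1}$ and $\overline{K_2}$ are linearly disjoint over $k$, and $\Gal_{K_1K_2}$ maps onto $\Gal_{K_1}\times\Gal_{K_2}$.

We first attach a projective curve to $X$. Let $C$ be the complete smooth model of $X$. By Rosenlicht's theory \cite[Chapters III and V]{Se}, the rational map from $C$ to $A$ has a least modulus $\mathfrak m=\sum m_PP$, whose support is the set of points where the map is not defined. Up to translation, the map factors through a surjective homomorphism $J_{\mathfrak m}\to A$ from the generalized Jacobian. Let $A'$ be the quotient of $J_{\mathfrak m}$ by the \emph{reduced} kernel. Then $A'\to A$ is bijective on $k$-points and on $\Omega$-points. Since $J_{\mathfrak m}\to A'$ is smooth, the invariant one-forms on $A'$ pull back injectively to $H^0(C,\Omega^1_C(\mathfrak m))$. Let $\omega_1,\ldots,\omega_n$ be a basis of their image, and define
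$$g:=(\omega_1:\cdots:\omega_n):C\to\PP^{n-1},\qquad\Gamma:=g(C).$$
The curve $\Gamma$ lies in no hyperplane. Hence up to $n$ independent generic points of $\Gamma$ are always linearly independent.

A \emph{relation of length $m$} consists of generic points $x_1,\ldots,x_m$ of $X$ and signs $e_i=\pm1$ such that
$$e_1x_1+\cdots+e_mx_m\in A(k).$$
Its \emph{rank} is the transcendence degree of $K:=k(x_1,\ldots,x_m)$. A \emph{basis} is a maximal set of indices whose points are independent. The relation is \emph{tight} if its length is twice its rank. Its \emph{weight} is the dimension of the space of $\Gal_K$-coinvariants of
$$\sF^{e_1}_{x_1}\otimes\cdots\otimes\sF^{e_m}_{x_m},\qquad\text{where }\sF^{1}:=\sF,\quad\sF^{-1}:=\sF^\vee.$$

\begin{lem}\label{dim}
A relation of length $m<2n$ and rank $r$ has $2r\le m$. If it is tight, then the points $g(x_i)$ span a $\PP^{r-1}$, and the complement of every basis is a basis.
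\end{lem}
\begin{proof}
Let $v_i\in K^n$ be the vector with entries $(\omega_a/\omega_1)(x_i)$, and let $\eta_i:=x_i^\star\omega_1\in\Omega^1_{K/k}$. The $\eta_i$ span $\Omega^1_{K/k}$, which has dimension $r$ because $k$ is perfect. The relation also holds in $A'$. Pulling back invariant forms gives
$$\sum_ie_iv_i\otimes\eta_i=0.$$
So $\partial\mapsto(e_i\eta_i(\partial))_i$ embeds the $r$-dimensional space of derivations of $K/k$ in the space of linear relations among the $v_i$. The $v_i$ span a space of dimension at least $\min(r,n)$. Hence $r+\min(r,n)\le m$, and therefore $r<n$ and $2r\le m$.

If $m=2r$, then the $v_i$ span a space of dimension exactly $r$, and every linear relation among them comes from a derivation. Let $B$ be a basis. A derivation killed by all the $\eta_j$ with $j\notin B$ gives a linear relation among the $v_i$ with $i\in B$, so it is zero. Thus the $\eta_j$ with $j\notin B$ span $\Omega^1_{K/k}$, and the corresponding $r$ points are independent.
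\end{proof}

\begin{lem}\label{split}
In a tight relation of rank $r<n$, suppose that $x_1$ and $x_2$ are not independent. Then $(x_1,x_2)$ and $(x_3,\ldots,x_{2r})$ are tight relations, independent of each other, and the weight of the given relation is the product of their weights.
\end{lem}
\begin{proof}
No basis contains both $1$ and $2$. By Lemma \ref{dim}, no basis omits both. So $k(x_3,\ldots,x_{2r})$ has transcendence degree $r-1$, and is independent of $k(x_1,x_2)$. The point $e_1x_1+e_2x_2$ is rational over both fields, hence over $k$. The assertion on weights holds because $\Gal_K$ maps onto the product of the two Galois groups.
\end{proof}

Tight relations of rank one are easy to list. If $e_1=-e_2$, then $x_1-x_2$ stabilizes $X$, so $x_1=x_2$ and the weight is $1$. If $e_1=e_2$, then $x_2=c-x_1$ with $c-X=X$. There is at most one such $c$, and the weight is $1$ if $(X,\sF)$ is symmetric and $0$ otherwise.

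We call a tight relation of rank at least two \emph{exotic} if any two of its points are independent. By Lemma \ref{split}, every tight relation of rank less than $n$ splits into relations of rank one and at most one exotic relation.

\section{Curves with many multisecants}
By Lemma \ref{dim}, an exotic relation of rank $r<n$ gives $2r$ distinct points of $\Gamma$ in the span of $r$ independent generic points. We now show that, for $r\le n-2$, this forces $\Gamma$ to come from the additive group.

\begin{prop}\label{secant}
Let $2\le r\le n-2$, and suppose that the span of $r$ independent generic points of $\Gamma$ contains at least $2r$ points of $\Gamma$. Then there are a power $q$ of $p$, a group $\mu$ equal to $\{1\}$ or to $\F_q^\times$, and a dominant rational map $\pi$ from $\A^1$ to $\Gamma$, with the following properties.
\begin{itemize}
\item[(1)] The preimage in $\Omega$ of a generic point of $\Gamma$ is a single $\mu$-orbit.
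\item[(2)] If $t_1,\ldots,t_r\in\Omega$ are independent, then every point of $\Gamma$ in the span of the $\pi(t_i)$ is of the form $\pi(\sum\lambda_it_i)$, with $\lambda_i\in\F_q$ not all zero.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: the generic hyperplane section.} Let $H$ be the hyperplane spanned by $n-1$ independent generic points of $\Gamma$, and let $\Sigma:=H\cap\Gamma(\Omega)$. The points of this finite set are algebraic over $k(H)$, so $k(H)$ has transcendence degree $n-1$. Any $n-1$ linearly independent points of $\Sigma$ determine $H$, so they too are independent generic points. Any two such ordered sets are conjugate under $\Aut(\Omega/k)$, by an automorphism which necessarily preserves $\Sigma$. Thus the linear sections of $\Sigma$ form a geometric lattice of rank $n-1\ge3$ whose automorphism group is transitive on ordered bases.

By Kantor's theorem \cite[Theorem 2]{Kan}, such a lattice is one of the following:
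\begin{itemize}
\item a truncation of a Boolean lattice, or of a projective or affine geometry over a finite field $\F_q$;
\item the lattice of $S(3,6,22)$, $S(4,7,23)$ or $S(5,8,24)$;
\item the lattice, of rank three, of the $65$-point unital of $PSU(3,4)$.
\end{itemize}
Our hypothesis excludes the Boolean case.

For the three Steiner systems, projection from at most two of the points gives $22$ points of $\PP^3$, no three collinear, whose plane sections through three points are the blocks of $S(3,6,22)$. Two distinct blocks which meet have exactly two common points. Take two disjoint pairs in one block. Their secants meet in a point $o$, which is not one of the $22$. Let $e$ be one of the $22$ points, off the plane of two secants through $o$. The planes joining $e$ to these secants give two blocks, whose second common point is on the line $oe$. Apply this first to the original two secants, and then to one of them and a new one. We find that each of the $22$ points is on a secant through $o$. There are thus $11$ such secants, and the plane of any two contains exactly three. This is impossible, since $3$ does not divide $\binom{11}2$.

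The automorphism group $P\Gamma U(3,4)$ of the unital has order $65\cdot64\cdot60$. Let $u_1,u_2\in\Sigma$. The $60$ points off the line $u_1u_2$ are all generic over $\overline{k(u_1,u_2)}$. So the automorphisms of $\Omega$ which preserve $H$ and fix $\overline{k(u_1,u_2)}$ pointwise permute them transitively, and induce the whole two-point stabilizer. They fix all five points of the line. But the two-point stabilizer in $PSU(3,4)$ moves the other three points of the line, a contradiction.

Hence $\Sigma$ is a projective or an affine space over $\F_q$, of dimension at least $n-2$. Up to $n-1$ of its points are linearly independent exactly when they are in general position in that space. Its subspaces of dimension at most $n-3$ are the full intersections of $\Gamma$ with their spans. Put $\mu:=\F_q^\times$ in the projective case, and $\mu:=\{1\}$ in the affine case.

\emph{Step 2: planes.} Let $\Pi$ be a plane of the space $\Sigma$. It spans a $\PP^2$ over $\Omega$. In the affine case, we claim that the lines of each parallel class of $\Pi$ meet in one point of this $\PP^2$, and that these \emph{points at infinity} are collinear.

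Suppose first that $q\le3$. Then $q^{r-1}\ge2r$ forces $r\ge3$ and $n\ge5$, so $\Pi$ lies in a three-dimensional subspace of $\Sigma$ which spans a $\PP^3$. The lines of a parallel class of this subspace are pairwise coplanar and not all coplanar, so they are concurrent. The points at infinity of $\Pi$ also lie in the span of a parallel plane, so they are collinear.

Suppose next that $q\ge4$. Given three parallel lines, choose coordinates $(x,y)$ on $\Pi$ in which they are $x=c_1$, $x=c_2$ and $x=0$. Choose $b\notin\{0,c_1,c_2\}$ and $\lambda\notin\{0,1\}$ in $\F_q$. Consider the triangle $(c_1,c_1)$, $(c_2,c_2)$, $(0,b)$ and its image under $(x,y)\mapsto(x,\lambda y)$. Corresponding sides meet on the line $y=0$ of $\Pi$. By the converse of Desargues' theorem in $\PP^2$, the three given lines are concurrent. Any three points at infinity are then collinear, by Desargues' theorem for two homothetic triangles with sides in the given directions. This proves the claim.

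The points at infinity are distinct and are not in $\Pi$, so they extend the embedding of $\Pi$ to its projective completion. In both cases we may therefore apply the fundamental theorem of projective geometry. It shows that $\F_q\subset\Omega$, and that $\Pi$ is the image of a set $\widetilde\Pi\subset\Omega^n$ of the following kind. In the projective case, $\widetilde\Pi$ is the set of nonzero $\F_q$-linear combinations of three linearly independent vectors. In the affine case, it is the set of their $\F_q$-affine combinations. We call $\widetilde\Pi$ a \emph{lift} of $\Pi$. A nonzero scalar multiple of a lift is a lift.

\emph{Step 3: comparison of lifts.} In the affine case, the point at infinity of a line $u_1u_2$ does not depend on the plane used to define it. For $q\ge3$, it is the only point not on $\Gamma$ of the $\F_q$-subline through any three points of the line. For $q=2$, consider the planes through $u_1,u_2$ and two further points $u_3$, $u_3'$, and choose $u_4$ generic over all four. Each of the two planes lies in a three-dimensional subspace together with the plane $u_1u_2u_4$. So all three planes give the same point, by Step 2.

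Let $a_1,a_2\in\Omega^n$ lie over independent generic points $u_1,u_2$ of $\Gamma$. In the projective case, say that they are \emph{matched} if $a_1+a_2$ lies over a point of $\Gamma$. In the affine case, say that they are matched if $a_1-a_2$ lies over the point at infinity of $u_1u_2$. This notion is invariant under $\Aut(\Omega/k)$ and under simultaneous scaling. Any two nonproportional vectors of a lift are matched. Given $a_1$ and $u_2$, the vectors over $u_2$ matched with $a_1$ form one $\mu$-orbit.

Choose a rational section $v$ of the affine cone over $\Gamma$. If $v(u_1)$ is matched with $\rho\,v(u_2)$, put $R(u_1,u_2):=\rho^{\#\mu}$. By invariance, some $p$-power of $R$ is a rational function on $\Gamma\times\Gamma$. Using a lift of the plane through independent points $u_1,u_2,u_3$, we get
$$R(u_1,u_2)R(u_2,u_3)=R(u_1,u_3).$$
Specializing $u_1$, we find $h$ in the perfect closure of $k(\Gamma)$ with $R(u,u')=h(u')/h(u)$. Let $Y\subset\A^n$ be the Zariski closure of the set of vectors $c\,v(u)$ with $u$ generic and $c^{\#\mu}=h(u)$. It is a curve over $k$, and its fibre over a generic point of $\Gamma$ is one $\mu$-orbit. Any two of its points over independent generic points are matched.

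\emph{Step 4: the group.} Let $a_1,a_2,a_3\in Y$ lie over independent generic points. A lift of their plane which contains $a_1$ also contains $a_2$ and $a_3$. Every vector of this lift is matched with $a_1$ or with $a_2$, and so lies in $Y$. By density, $Y$ is stable under $\F_q$-linear combinations in the projective case, and under $\F_q$-affine combinations in the affine case.

In the projective case $Y$ is thus a subgroup. It is connected, because $\mu$ permutes its components transitively and preserves the identity component. In the affine case $Y$ is irreducible, and is a coset of an $\F_q$-stable subgroup. In either case the subgroup is isomorphic to $\G_a$, on which $\F_q$ can act only by scalars, through an automorphism of $\F_q$. We obtain $\pi:\A^1\cong Y\dashrightarrow\Gamma$, which satisfies (1). The linear, respectively affine, $\F_q$-combinations of $t_1,\ldots,t_r$ give $(q^r-1)/(q-1)$, respectively $q^{r-1}$, distinct points of $\Gamma$ in the span of the $\pi(t_i)$. By Step 1 there are no others. This proves (2).
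\end{proof}

\section{Recognition of the Gaussian case}
For $t\in\Omega\setminus k$, let $K_t$ be the field generated over $k$ by all solutions $w$ of all equations $L(w)=t$, with $L$ a nonzero additive polynomial over $k$. It is a perfect field, normal over $k(t)$, and $\Aut(K_t/k(t))$ is abelian of exponent $p$.

Given finitely many nonzero additive polynomials $L_i$ and a power $q$ of $p$, there is a nonzero $\F_q$-linear $L$ which factors as $L_i\circ L_i'$ for every $i$. Indeed, in the ring of additive polynomials, viewed as a right $k$-vector space, each nonzero right ideal has finite codimension, while the $\F_q$-linear polynomials form a subspace of infinite dimension. So $K_t$ is the directed union of the fields $k(w)$, where $L(w)=t$ and $L$ is $\F_q$-linear.

\begin{lem}\label{lift}
Let $t_1,\ldots,t_r$ be independent, and let $s=\sum\lambda_it_i$ with $\lambda_i\in k$ and $\lambda_1\lambda_2\neq0$. Then every element of $\Gal_{K_s}$ extends to an automorphism of $\overline{k(t_1,\ldots,t_r)}$ which is trivial on each $\overline{k(t_i)}$.
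\end{lem}
\begin{proof}
Let $R$ be the compositum of the $\overline{k(t_i)}$. We must show that $R\cap\overline{k(s)}\subset K_s$. This intersection is normal over $k(s)$, and $K_s$ is perfect. So it suffices to treat a finite Galois extension $k(Y)/k(s)$ contained in $R$. Here $Y$ denotes the normalization of the affine $s$-line in that extension.

Put $\kappa:=\overline{k(t_2,\ldots,t_r)}$, $t:=\lambda_1t_1$, and $b:=s-t\in\kappa\setminus k$. The extension $\kappa(Y)/\kappa(t)$ lies in $\kappa\cdot\overline{k(t)}$, so it comes from a covering $Y'$ of the $t$-line defined over $k$. Thus translation by $b$ lifts to an isomorphism $Y'_\kappa\cong Y_\kappa$. Specializing, the same is true over $k$ for all but finitely many values of $b$. Taking differences, every translation of the $s$-line lifts to an automorphism of $Y$.

Hence $Y\to\A^1$ is \'etale, and $Y$ has infinitely many automorphisms. So $Y$ is $\A^1$ or $\G_m$. If it were $\G_m$, some element of the Galois group would exchange the two points at infinity and would have a fixed point, which is impossible. So $Y=\A^1$. The Galois group acts freely, hence by translations, and $s=L(w)$ for an additive polynomial $L$ in a suitable coordinate $w$ on $Y$.
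\end{proof}

\begin{thm}\label{recog}
If there is an exotic relation of rank $r\le n-2$ and of nonzero weight, then $(X,\sF)$ is Gaussian.
\end{thm}
\begin{proof}
Proposition \ref{secant} applies. We may write $g(x_i)=\pi(t_i)$ for $1\le i\le2r$, where the $t_i$ are $\F_q$-linear forms in $r$ independent variables. These forms are pairwise nonproportional, and $x_i$ is algebraic over $k(t_i)$.

For each index $j$ we will use the following construction. Choose a basis $B'$ containing $j$. Its complement $B$ is a basis, by Lemma \ref{dim}. Then $t_j=\sum_{i\in B}\lambda_it_i$, with at least two nonzero coefficients $\lambda_a,\lambda_b$. By Lemma \ref{lift}, any $\sigma\in\Gal_{K_{t_j}}$ has an extension $\tilde\sigma$ which is trivial on $\overline{k(t_i)}$ for all $i\in B$. This $\tilde\sigma$ fixes all $2r$ of the $t_i$, and so preserves each $\overline{k(t_i)}$.

\emph{Step 1: $x_j$ is rational over $K_{t_j}$.} Apply $\tilde\sigma$ to the relation and subtract:
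$$\sum_{i\in B'}e_i(\tilde\sigma x_i-x_i)=0.$$
The terms are rational over the independent fields $\overline{k(t_i)}$, $i\in B'$, so each lies in $A(k)$. Then $\sigma x_j-x_j$ stabilizes $X$, and $\sigma x_j=x_j$.

Choose a nonzero $\F_q$-linear polynomial $L$. Solve $L(w_i)=t_i$ for $i$ in one basis, and define the other $w_i$ by the same linear forms as the $t_i$. Then $L(w_i)=t_i$ for all $i$. We may choose $L$ so that $x_i=\phi_i(w_i)$ for all $i$, with $\phi_i$ a rational map from $\A^1$ to $X$. We remain free to replace $L$ by an $\F_q$-linear right multiple. We view the $w_i$ as linear forms on an affine space $W$ of dimension $r$.

\emph{Step 2: reduction to rank one.} The weight is nonzero. So there are irreducible constituents $\sA_i$ of the representations $\sF_{x_i}^{e_i}$ of $\Gal_{k(w_i)}$ such that $\bigotimes_i\sA_i$ has nonzero coinvariants under $\Gal_{k(W)}$. The tensor product of the $\sA_i$ over a basis is irreducible. Therefore
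$$\bigotimes_{i\in B'}\sA_i\cong\bigotimes_{i\in B}\sA_i^\vee.$$
The element $\tilde\sigma$ acts trivially on the right side, so $\sigma$ acts on $\sA_j$ by a scalar. Thus the projective image of $\sA_j$ has exponent dividing $p$, and is finite by Burnside's theorem. Its kernel is an open subgroup containing $\Gal_{K_{t_j}}$. This holds for every $j$. After replacing $L$, each $\sA_j$ is a multiple of a character $\sL_j$, and $\bigotimes_i\sL_i(w_i)$ is trivial.

\emph{Step 3: three differences.} Fix $j$. Let $\xi_1\in W(k)$ be dual to $w_j$ in the coordinates $(w_i)_{i\in B'}$. Let $\xi_2,\xi_3$ be dual to $w_a,w_b$ in the coordinates $(w_i)_{i\in B}$. The form $w_j$ is nonzero on all three vectors, while every other $w_i$ vanishes on at least one of them. Take differences in these three directions, with independent increments, of the constant map $\sum_ie_i\phi_i(w_i)$ and of the trivial character $\bigotimes_i\sL_i(w_i)$. All terms but the $j$-th disappear. We get $\Delta^3\phi_j=0$, and $\Delta^3\sL_j$ is generically trivial.

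These identities express $\phi_j$ and $\sL_j$ near any given point of $\A^1$ in terms of seven general translates. So $\phi_j$ is a quadratic morphism, and $\sL_j$ extends to a quadratic local system on $\A^1$.

\emph{Step 4: the shape of $\phi_j$.} Drop the index $j$. By Proposition \ref{secant}(1), the fields $k(g(x))$ and $k(t^{\#\mu})$ have the same perfect closure. The extension $k(w)/k(t^{\#\mu})$ is normal, and its automorphisms are the maps $w\mapsto\lambda w+c$ with $\lambda\in\mu$ and $L(c)=0$. So $k(w)/k(x)$ is normal, and its automorphism group is a finite group of affine maps. By Clifford's theorem, $\phi^\star\sF^e$ is a direct sum of transforms of $\sL$ by affine maps. These are quadratic, as are their duals.

After a translation of $w$, the automorphism group is $\Lambda\rtimes\mu_N$, with $\Lambda\subset k$ a finite additive group and $N$ prime to $p$. Its field of invariants is generated by $L_0(w)^N$, where $L_0(w):=\prod_{c\in\Lambda}(w-c)$. That field is purely inseparable over $k(x)$. Hence $k(x)$ is generated by $(L_0(w)^{p^f})^N$ for some $f\ge0$. Since $L_0^{p^f}$ is additive, $(X,\sF)$ is Gaussian.
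\end{proof}

\section{Determination of the monodromy groups}
We first bound the rank $D$ from below.

\begin{lem}\label{rank}
We have $D\ge n-1$. If $(X,\sF)$ is symmetric, then $D\ge2(n-1)$.
\end{lem}
\begin{proof}
Enlarge $\F$ so that the points of $\mathfrak m$ are rational. Let $P$ be a point with $m_P\ge2$. The kernel $U_P\cong\G_a$ of $J_{\mathfrak m}\to J_{\mathfrak m-P}$ has nontrivial image in $A$, because $\mathfrak m$ is minimal. By class field theory, two characters of $A(E)$ define the same character of the upper numbering subgroup $I(P)^{m_P-1}$ only if they agree on the image of $U_P(E)$. The order of this image tends to infinity with $\#E$, while $\sF$ contains only finitely many characters of $I(P)^{m_P-1}$. So, outside a proportion of $\chi$ which tends to zero, $\sF\otimes\sL_\chi$ has no invariants under $I(P)^{m_P-1}$. All its slopes at $P$ are then at least $m_P-1$.

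We may therefore compute $D$ with a character $\chi$ having this property at every such $P$. The normalization of $X$ is the complement in $C$ of the support of $\mathfrak m$. The Euler--Poincar\'e formula on it gives
$$D\ge{\rm rank}(\sF)\,(2\,{\rm genus}(C)-2+\deg\mathfrak m)\ge\deg\Omega_C^1(\mathfrak m)\ge\deg(g)\deg(\Gamma).$$
Since $\Gamma$ spans $\PP^{n-1}$, its degree is at least $n-1$.

It remains to show that $\deg(g)\ge2$ if $\iota(x)=c-x$ preserves $X$. We have $\iota^\star\omega_a=-\omega_a$, so $g\circ\iota=g$. This suffices unless $\iota$ is the identity on $X$. In that case $A'$ is killed by $2$, so $p=2$ and $A'\cong\G_a^n$ \cite[Chapter VII]{Se}. The $\omega_a$ are then exact. In characteristic $2$ the ratio of two exact forms on a curve is a square, so $g$ is inseparable.
\end{proof}

\begin{lem}\label{moment}
Let $r<n$, and let $Z\subset X_k^{2r}$ be defined by
$$x_1+\cdots+x_r-x_{r+1}-\cdots-x_{2r}=0.$$
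Then $\dim Z\le r$, and the generic points of the $r$-dimensional components of $Z$ are tight relations of rank $r$. The sum of their weights is at least $M_{2r}(G_{geom})$.
\end{lem}
\begin{proof}
The nonconstant coordinates of the generic point of a component form a relation, whose rank is the dimension of the component. So Lemma \ref{dim} gives the first two assertions.

Let $K_!$ and $K_*$ be the convolutions, for $*_!$ and for $*_*$, of $r$ copies of $M$ and $r$ copies of $M^\vee$. Both $M$ and $M^\vee$ are sheaves placed in degree $-1$. By proper base change, the stalk $\sH^0(K_!)_0$ is the group $H^{2r}_c$ of $Z$ with coefficients in the external product of these sheaves. Since $\dim Z\le r$, its dimension is the sum of the weights in question.

The complex $K_!$ is mixed of weight $\le0$, and $K_*$ is mixed of weight $\ge0$. The image $I$ of ${}^p\sH^0(K_!)\to{}^p\sH^0(K_*)$ is therefore pure of weight zero, and geometrically semisimple \cite[5.3.8]{BBD}. It represents the tensor product in the Tannakian category. So $M_{2r}(G_{geom})$ is the multiplicity of $\delta_0$ in $I$.

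The $\delta_0$-isotypic part of $I$ gives a quotient, pure of weight zero, of the middle term of the exact sequence
$$\sH^{-1}({}^p\tau_{>0}K_!)_0\to\sH^0({}^p\tau_{\le0}K_!)_0\to\sH^0(K_!)_0.$$
The complex ${}^p\tau_{>0}K_!$ is mixed of weight $\le0$ \cite[5.4.1]{BBD}, so the left term is mixed of weight $\le-1$. Hence the multiplicity is at most $\dim\sH^0(K_!)_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is in Proposition \ref{finite}. Suppose that $(X,\sF)$ is not Gaussian, that $n\ge4$, and that $r\le n-2$. By Lemma \ref{split} and Theorem \ref{recog}, an $r$-dimensional component of $Z$ of nonzero weight splits into $r$ independent relations of rank one. By the list following Lemma \ref{split}, it has weight one, and it is determined by the resulting partition of the $2r$ indices into pairs. If $(X,\sF)$ is not symmetric, each pair has opposite signs. Lemma \ref{moment} now gives
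$$M_{2r}(G_{geom})\le\begin{cases}r!&\text{if $(X,\sF)$ is not symmetric,}\\1\cdot3\cdots(2r-1)&\text{if $(X,\sF)$ is symmetric.}\end{cases}$$
By Lemma \ref{rank}, we have $D\ge r$ in the first case and $D\ge2r$ in the second. Classical invariant theory then shows that the right side is $M_{2r}(G_{cl})$.

The reductive group $G:=(\G_m\cdot G_{geom})\cap G_{cl}$ agrees with $G_{geom}$ up to scalars, so it has the same moments and the same derived group. As $G\subset G_{cl}$, the inequality above is an equality. Taking $r=2$, Larsen's alternative \cite[Theorem 1.1.6]{Ka-LA} says that $G$ contains the derived group of $G_{cl}$ or is finite modulo scalars. This proves (3).

If $n\ge6$, then $M_8(G)=M_8(G_{cl})$ and $D\ge5$. By the theorem of Guralnick and Tiep \cite[Theorem 1.4]{G-T}, a closed reductive subgroup of $G_{cl}$ with these two properties contains the derived group of $G_{cl}$, with one exception: the group $2.J_2$ in $Sp(6)$. That exception does not occur, because $D\ge10$ in the symmetric case. This proves (2).
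\end{proof}

Corollary \ref{big} follows from Theorem \ref{main}(2) and Proposition \ref{finite}.

\section{Appendix: Relation of Gaussian pairs to Kubert's exponents}
Let $f_1,\ldots,f_n\in\F[z]$, with $n\ge2$, have distinct degrees, all prime to $p$, and suppose that they generate the field $k(z)$. Let $X\subset\G_a^n$ be the curve which they parametrize.

No nontrivial sum $\sum L_i(f_i)$ with additive $L_i$ is constant, because its nonzero terms have distinct positive degrees. So $X$ generates $\G_a^n$. A nonzero element of the stabilizer of $X$ would act on the $z$-line with order $p$, so by $z\mapsto z+b$ with $b\neq0$. But $f_i(z+b)-f_i(z)$ is not constant when $\deg f_i>1$. So $X$ has trivial stabilizer.

\begin{prop}\label{kubert}
If $(X,\sF)$ is Gaussian, then, after a translation of $z$, the prime-to-$p$ parts of all the positive exponents occurring in $f_1,\ldots,f_n$ lie in a single one of the following sets:
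\begin{itemize}
\item[(a)] $\{1\}\cup\{p^a+1:a\ge0\}$;
\item[(b)] $\{(p^a+1)/2:a\ge0\}$, with $p$ odd;
\item[(c)] $\{(q^a+1)/(q+1):a\ge1\text{ odd}\}$, with $q$ a power of $p$.
\end{itemize}
Conversely, under this condition $(X,\overline{\Q_\ell})$ is Gaussian.
\end{prop}
\begin{proof}
Write $[e]$ for the sum of the $p$-adic digits of $e$. Up to sign, $\Delta^3(w^e)$ is the sum of the terms of $(w+h_1+h_2+h_3)^e$ which are divisible by $h_1h_2h_3$. By Lucas' theorem, it vanishes exactly when $[e]\le2$. So a polynomial is quadratic exactly when all its exponents have $[e]\le2$.

The coordinate of Definition \ref{gaussian} is a coordinate on the normalization of $X$, so it differs from $z$ by an affine substitution. Since $L$ is surjective, $f_i(L(w)^N)$ is quadratic exactly when $f_i(w^N)$ is. The condition is thus that $[Ne]\le2$ for the prime-to-$p$ part $e$ of each exponent. For $N=1$ this is (a). For $N>1$, each $Ne$ has the form $p^a+1$. The integers $e$ have no common factor, because the $f_i$ generate $k(z)$. So $N$ is the greatest common divisor of these numbers $p^a+1$. Hence either $N=2$, or $N=q+1$ and every $p^a$ is an odd power of $q$. These are (b) and (c). For the converse, take $L(w)=w$ and $N=1$, $2$ or $q+1$.
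\end{proof}

Thus, if $n\ge6$ and the $f_i$ are not of one of these three shapes, then $G_{geom}$ contains $SL(D)$, $Sp(D)$ or $SO(D)$ for every $\sF$.

\begin{rmk}\label{four}
Take $p=3$, $(f_1,f_2,f_3,f_4)=(z,z^2,z^4,z^5)$, and $\sF$ constant. None of the sets (a), (b), (c) contains both $4$ and $5$, so this pair is not Gaussian. Its monodromy group is nevertheless finite \cite[Theorem 11.2.3]{Ka-Ti}. So the bound $n\ge6$ in Theorem \ref{main}(2) cannot be lowered to $n\ge4$.
\end{rmk}

\end{document}
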